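# Finite left-distributive algebras and second-order arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Laver tables $A_n$ have a monogenic limit $A_\infty$, which is known to be free only under large cardinal hypotheses. Dougherty and Jech showed that this freeness is equivalent to the existence of a nontrivial embedding algebra, and that primitive recursive arithmetic does not prove it. Qi extended the unprovability to Peano arithmetic. We extend it to full second-order arithmetic, and hence to ZFC without the power set axiom. More precisely, if $A_\infty$ is free, then the function counting its critical points eventually dominates every provably total recursive function of second-order arithmetic.

## 1. Introduction

The Laver table $A_n$ is the set $\{0,\dots,2^n-1\}$ with the unique operation satisfying $a(bc)=(ab)(ac)$ and $a\cdot1=a+1 \bmod 2^n$. These algebras form an inverse system, and the element $1$ generates a subalgebra $A_\infty$ of the limit. The algebra $A_\infty$ is free exactly when the periods of the rows $1\cdot1,1\cdot2,\dots$ of the tables are unbounded.

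By work of Laver and Steel [8], $A_\infty$ is free if there is a nontrivial elementary embedding $V_\lambda\to V_\lambda$. Dougherty and Jech [6] proved that freeness is equivalent to the existence of a nontrivial embedding algebra, in which functions on $\omega$ take the place of elementary embeddings. It is also equivalent to the totality of a recursive function $F$ which counts critical points. Dougherty [5] had shown that $F$ outgrows all primitive recursive functions, so freeness is unprovable in primitive recursive arithmetic. Qi [11], working with elementary embeddings, showed that $F$ dominates the provably total functions of Peano arithmetic. This is the strongest earlier bound known to us; see also [1, §5].

The main result of this paper, Theorem 6.1, replaces Peano arithmetic by $Z_2$, second-order arithmetic with full comprehension. No large cardinal is assumed.

The proof uses no ordinal notations. In section 3 we define a rewriting system on finite words. In section 4 we represent words by sets of critical points, in such a way that each rewriting step lowers the largest point. In section 5 we read a word as a set theory with reflection axioms, and show that rewriting preserves inconsistency. A proof in $Z_2$ that a computation halts then starts a rewriting sequence whose end bounds the result of the computation.

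## 2. The embedding algebra

Let $u_0=1$ and $u_{n+1}=1\cdot u_n$. Let $F(n)$ be the largest $m$ such that $u_n=0$ in $A_m$, if there is one.

**Theorem 2.1** (Dougherty and Jech [6, Theorems 4.4 and 5.2]). *The following are equivalent, provably in $Z_2$: $A_\infty$ is free; the periods of $1$ in the algebras $A_n$ are unbounded; $F$ is total; there is a nontrivial embedding algebra.* ∎

**Theorem 2.2** (Dougherty and Jech [6, Proposition 5.4, §§7, 9]). *Suppose $A_\infty$ is free. Then there is an algebra with operations $\cdot$ and $\circ$ whose elements, called embeddings, act on $\omega$ as strictly increasing functions. Each embedding $e$ has a least moved number $\operatorname{cr}e$, the operation $\circ$ acts as composition, and*
$$(e\cdot f)(e(x))=e(f(x)),\qquad \operatorname{cr}(e\cdot f)=e(\operatorname{cr}f).\tag{2.1}$$
*There is an embedding $j$ with $\operatorname{cr}j=0$ and $j^n(0)=F(n)$ for all $n$.* ∎

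For the rest of this section and in section 4, assume that $A_\infty$ is free. Write $\kappa_n=F(n)$.

Consider an assertion that some embedding has a given critical point and sends given numbers to given numbers. By (2.1), it remains true when an embedding $e$ is applied to all these numbers. The same therefore holds for any property built from such assertions and inequalities by conjunction and existential quantification. We call this *transfer*. All the properties defined in section 4 are of this kind.

**Lemma 2.3.** *Let $x_1<\dots<x_l$ and $y_1<\dots<y_l$ be powers of $2$ with $x_i<y_i$. Then some embedding with critical point $\kappa_{x_1}$ sends each $\kappa_{x_i}$ to $\kappa_{y_i}$.*

*Proof.* Put $j_0=j$ and $j_{i+1}=j\cdot j_i$. By (2.1), $\operatorname{cr}j_i=\kappa_i$, and $j_i(\kappa_n)=\kappa_{n+1}$ for $n\ge i$. Put $n_1=y_1-x_1$ and $n_{i+1}=(y_{i+1}-y_i)-(x_{i+1}-x_i)$. These numbers are positive, since $y_{i+1}-y_i\ge y_{i+1}/2\ge x_{i+1}$. The composition $j_{x_1}^{n_1}\circ\dots\circ j_{x_l}^{n_l}$ is as required. ∎

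## 3. A rewriting system

A *letter* is either a *level* $\langle c\rangle$, where $c$ is a variable, or a *slot* $[\Sigma]$, where $\Sigma$ is a finite set of requests. A *request* is a pair $(a,C)$, where $a$ is a variable, called its *origin*, and $C$ is a nonempty finite string of letters. The *size* of a string counts its letters at all depths.

The slots between a level and the next level (or the end of the string) *belong* to that level. They have *indices* $1,2,\dots$, in order. Fix a variable $o$.

**Definition 3.1.** A string $W$ is a *word* if it begins with $\langle o\rangle$, its levels are distinct, each level has a slot, and, whenever $W=U[\Sigma]Z$ and $(a,C)\in\Sigma$:

1. $a$ is a level of $U$ other than $o$;
2. $UC$ is a word;
3. the last level $b$ of $UC$ is not $a$, and $a$ has at least as many slots in $UC$ as $b$ has.

A word is *terminal* if its only level is $o$. All its slots are then empty.

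Thus a request proposes another way to continue the part of the word preceding its slot. The levels introduced in $C$ are bound variables, and we rename them whenever necessary.

Suppose $\langle a\rangle C$ ends with $\langle b\rangle[\Delta_1]\dots[\Delta_k]$, where $b\ne a$ and $a$ has at least $k$ slots. Make a second copy of $\langle a\rangle C$, renaming $a$ to $b$ and giving new names to its other levels. This copy has the form $\langle b\rangle[\Delta'_1]\dots[\Delta'_k]Z$. Let $\operatorname{gl}(a,C)$ be obtained from $\langle a\rangle C$ by replacing each $\Delta_i$ with $\Delta_i\cup\Delta_i'$ and appending $Z$. It consists of two copies of $\langle a\rangle C$ which overlap in one level and $k$ slots.

**Definition 3.2.** For a nonterminal word $W$ and $K\ge1$, define $W\{K\}$ as follows.

**(S)** If $W=U[\Sigma_0][\Sigma]$, then $W\{K\}=U[\Sigma_K]$, where
$$\Sigma_{i+1}=\Sigma_i\cup\{(a,[\Sigma_i]C):(a,C)\in\Sigma\}.$$

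**(L)** If $W=U\langle c\rangle[\Sigma]$, then
$$W\{K\}=UZ_1\dots Z_K[\emptyset]^K[\Sigma'],\qquad \Sigma'=\{(a,\langle c\rangle C):(a,C)\in\Sigma,\ a\ne c\}.$$
Here each $Z_i$ is the concatenation of the strings $\operatorname{gl}(c,C)$ for $(c,C)\in\Sigma$, with new names for all their levels.

The result is again a word. Indeed, when a request is moved or copied by these rules, the number of slots of $b$ in 3.1(3) is unchanged, and that of $a$ does not decrease.

Write $V\sqsubseteq W$ if $W$ arises from $V$ by inserting letters and adding requests to slots, in such a way that every slot of $V$ keeps its level and its index.

Our initial words will be
$$W_k=\langle o\rangle[\emptyset]\ \langle a\rangle[\emptyset]^k\ \langle b\rangle[\emptyset]^{k-1}[\{(a,[\emptyset])\}]\qquad(k\ge1).$$

## 4. Realizing words by critical points

Intervals $I=[I^-,I^+]$ are intervals of $\omega$ with $I^-<I^+$, and $eI$ means $[e(I^-),e(I^+)]$. Write $I\to J$ if $I^+<J^-$ and some embedding $e$ has $\operatorname{cr}e=I^-$ and $eI\subseteq J$. Say that $t$ *throws $w$ into $J$* if
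$$w<J^-\le t(w)\qquad\text{and}\qquad t(J^-)\le J^+.$$

**Lemma 4.1.** *Suppose $J\to J'$.*

(i) *If $I\to J$, then $I\to J'$.*

(ii) *If $t$ throws $w$ into $J$, then some $t'$ with the same critical point throws $w$ into $J'$ and has $t'(x)=t(x)$ whenever $t(x)<J^-$.*

*Proof.* Let $e$ witness $J\to J'$. For $x<J^-$ and any $t$, we have $(e\cdot t)(x)=e(t(x))$. So if $t$ witnesses $I\to J$, then $e\cdot t$ witnesses $I\to J'$. For (ii) take $t'=e\cdot t$. The only further point to check is
$$t'(J'^-)\le t'(e(J^-))=e(t(J^-))\le J'^+.$$ ∎

We first need a way to supply the large numbers $K$. The following device is adapted from Qi's $m$-lined triples [11].

**Definition 4.2.** A *counter* is a triple $\theta=(\theta_0,\theta_1,\theta_2)$ with $\theta_0<\theta_1<\theta_2$. It has *value at least $m$* if there are $m$ disjoint intervals $J\subseteq[\theta_1,\theta_2]$ with $[\theta_0,\theta_1]\to J$. An interval $G$ *feeds* $\theta$ if $[\theta_0,\theta_1]\to G$ and some embedding with critical point $\theta_2$ throws $\theta_2$ into $G$.

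For such $G$, a *$0$-room over $G$* is an interval $J$ with $G\to J$. An *$(r+1)$-room over $G$* is an interval above $G$ which contains $e[\theta_0,\theta_2]$ for some $e$ such that $e[\theta_0,\theta_1]$ is an $r$-room over $G$.

Put $H_0(m)=m+1$ and $H_{r+1}(m)=H_r^m(m)$. Every primitive recursive function is bounded on the arguments $m\ge2$ by some $H_r$.

**Lemma 4.3.** *Let $\theta$ have value at least $m\ge2$, and let $J$ be an $r$-room over $G$.*

(i) *If $r>0$, then $J$ contains $m$ disjoint $(r-1)$-rooms, and hence $m$ disjoint $0$-rooms.*

(ii) *There is an embedding $e$ such that $e(J^-)\le J^+$ and $e\theta$ has value at least $H_r(m)$.*

*Proof.* (i) Take $e$ as in the definition of a room, and let $I$ be one of the $m$ intervals of the counter. By transfer, $e[\theta_0,\theta_1]\to eI$. A witness fixes $\theta$ and $G$, so it maps the $(r-1)$-room $e[\theta_0,\theta_1]$ to an $(r-1)$-room inside $eI$.

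(ii) If $r=0$, Lemma 4.1 gives $e$ with critical point $\theta_2$ which throws $\theta_2$ into $J$. The old intervals, together with $G$, show that $e\theta$ has value at least $m+1$.

If $r>0$, take $(r-1)$-rooms $J_1<\dots<J_m$ in $J$. Apply the induction hypothesis to $J_m$, and replace $\theta,G,J_1,\dots,J_{m-1}$ by their images under the resulting embedding. These images lie below $J^+$. Repeat with the image of $J_{m-1}$, and so on. The composition of the $m$ embeddings is as required. ∎

Fix $r\ge1$. The next definitions are relative to a counter $\theta$.

**Definition 4.4.** A *cell* $P$ is a tuple
$$p<D^-<D^+<G^-<G^+<y<z$$
above $\theta_2$ such that $G$ feeds $\theta$, the interval $[y,z]$ is an $(r+1)$-room over $G$, and some embedding $u$ satisfies
$$\operatorname{cr}u=D^-,\qquad G\to uD,\qquad u(G^-)\le y.\tag{4.1}$$
We write $p_P,G_P$, and so on, for the components.

Put $P\prec Q$ if $z_P<p_Q$, $G_P\to G_Q$, and some $t$ with $\operatorname{cr}t=D_P^-$ and $tD_P=G_P$ throws $G_P^-$ into $G_Q$. A *chain* is a sequence of cells $X_1\prec\dots\prec X_n$; its *end* is $z_{X_n}$. The chain *lies in* $P$ if
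$$p_P\le p_{X_1},\qquad G_P\to G_{X_1},\qquad z_{X_n}\le y_P.$$
Finally, $P$ *returns after $L$ below $w$* if some $f$ has $\operatorname{cr}f=p_P$, $L\prec fP$, and $f(y_P)\le w$.

Lemma 4.1 gives:
$$\text{if }L\prec P\text{ and }X\text{ lies in }P,\text{ then }L\prec X_1.\tag{4.2}$$
In particular, suppose $X$ lies in $P$, and $f$ witnesses that $P$ returns after $L$ below $w$. Then $L$ followed by $fX$ is a chain with end at most $w$.

The following lemma lets a cell store a chain in its predecessor.

**Lemma 4.5.** *Let $P\prec Q$, and let $J$ be a $0$-room over $G_Q$. There are embeddings $t$ and $v$, fixing all numbers $\le p_P$, such that*
$$t(J^-)\le J^+,\qquad v(J^-)\le y_{tP},$$
*and $vX$ lies in $tP$ for every chain $X$ which begins with $P$ and has end at most $J^-$.*

*Proof.* By Lemma 4.1, there is $t$ with $\operatorname{cr}t=D_P^-$ and $tD_P=G_P$ which throws $G_P^-$ into $J$. Let $u$ satisfy (4.1) for $P$, and put $v=t\cdot u$. Then $\operatorname{cr}v=G_P^-$, and
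$$v(J^-)\le v(t(G_P^-))=t(u(G_P^-))\le t(y_P).$$
Also $vG_P=v(tD_P)=t(uD_P)$, so transfer gives $tG_P\to vG_P$. Finally, $p_{vP}=p_P=p_{tP}$. ∎

**Definition 4.6.** A *realization* of a word consists of a counter and a chain, with one cell for each letter, such that every letter satisfies the appropriate condition below.

**(R1)** If $P$ is the cell of a level and $Q$ is the next cell, then $P$ returns after $P$ below $p_Q$.

**(R2)** If $Q$ is the cell of a slot, and $U$ is the part of the word before that slot, then $Q$ *holds* each request $(a,C)$ of the slot. This means that there is a chain $X$ lying in $Q$, with one cell for each letter of $C$, which has the following two properties.

- When the cells of $U$ are followed by $X$, the letters of $C$ satisfy (R1) and (R2) in $UC$.
- Let $B_0,\dots,B_k$ be the cells of the last level of $UC$ and its slots. Let $E_0,\dots,E_k$ be the cells of $a$ and its first $k$ slots in $UC$. Then some $h$ has $\operatorname{cr}h=p_{E_0}$ and $hE_i=B_i$ for $i\le k$, and $E_0$ returns after $hB_k$ below $y_Q$.

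Given cells for $U$, we say that $X$ *realizes $Z$ over $U$* if these cells followed by $X$ form a chain in which the letters of $Z$ satisfy (R1) and (R2).

Two observations will be used repeatedly. First, if $X$ realizes $Z$ over $U$, then so does its image under any embedding which fixes the counter and the cells of $U$. Second, by (4.2), the assertion that $Q$ holds a request depends on the earlier cells only through the sequences $E_i$ and $B_i$ of that request and of the requests nested in it. It therefore survives enlarging slots, and inserting letters with their cells, as long as those sequences stay the same.

**Proposition 4.7.** *Let $W$ be a nonterminal word of size at most $m$, realized with a counter of value at least $m\ge2$. If $(K+1)(m+2)\le H_r(m)$, then $W\{K\}$ has a realization with a smaller end and with a counter of value at least $H_r(m)$.*

*Proof.* Let $P,Q$ be the last two cells, and let $z$ be the original end. The room $[y_Q,z_Q]$ contains two disjoint $r$-rooms. Apply Lemma 4.3(ii) to the upper one, and replace the realization by its image. The counter now has value at least $H_r(m)$. The image of the lower room therefore contains $H_r(m)$ disjoint $0$-rooms, all between the new $y_Q$ and $z$.

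A *move* consists of applying Lemma 4.5 to the highest unused $0$-room, and then replacing the realization and the other unused rooms by their images under $t$. A move fixes the counter and the cells before $P$. It keeps $y_Q$ and the unused rooms below $z$. We continue to call the last two cells $P$ and $Q$.

*Rule* (S). Suppose $P$ holds the requests in $\Sigma_i$. Let $X$ witness that $Q$ holds $(a,C)\in\Sigma$. Then $PX$ realizes $[\Sigma_i]C$ over $U$, and the second clause of (R2) holds for this chain with bound $y_Q$.

Make a move. The chain $v(PX)$ lies in $tP$, and $v(y_Q)\le y_{tP}$. By transfer under $v$, the cell $tP$ holds $(a,[\Sigma_i]C)$. This applies to all members of $\Sigma$ at once. By transfer under $t$, the cell $tP$ still holds the requests in $\Sigma_i$, and $tQ$ holds those in $\Sigma$. After $K$ moves, delete $Q$.

*Rule* (L). If $X$ witnesses that $Q$ holds $(a,C)\in\Sigma$, then $PX$ realizes $\langle c\rangle C$ over $U$. Here (R1) holds for $P$ because $p_Q\le p_{X_1}$. As in the previous case, one move makes $P$, regarded as the cell of a slot following $U$, hold all the requests in $\Sigma'$. A second move, applied to the one-cell chain $P$, gives a chain which lies in the new $P$ and realizes $[\Sigma']$ over $U$.

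We now build $Z_1\dots Z_K[\emptyset]^K[\Sigma']$ from right to left. Suppose $Y$ lies in $P$ and realizes over $U$ the part $Z$ built so far.

To prefix $[\emptyset]$, take $f$ from (R1) for $P$. Then $P$ followed by $fY$ realizes $[\emptyset]Z$ over $U$, and has end at most $p_Q$.

To prefix $\operatorname{gl}(c,C)$, take $X$ and $h$ from (R2) for $(c,C)$, and let $f$ witness that $P$ returns after $hB_k$ below $y_Q$. Both $h$ and $f$ have critical point $p_P$. The chain $PX$ begins with $E_0,\dots,E_k$ and ends with $B_0,\dots,B_k$. The chain $h(PX)$ begins with $B_0,\dots,B_k$ and realizes the second copy of $\langle c\rangle C$ over $U$. The union of these two chains therefore realizes $\operatorname{gl}(c,C)$, each shared slot holding the requests of both copies. This union, followed by $fY$, realizes $\operatorname{gl}(c,C)Z$ over $U$, and has end at most $y_Q$.

These insertions do not alter any sequence $E_i$ or $B_i$. In the overlap, slots keep their indices. Inserting letters between $U$ and $Z$ is harmless because each such sequence beginning in $U$ lies entirely in $U$, as it did in the original realization.

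In both cases the new chain begins with $P$, so one move gives a copy of it lying in the new $P$. When the string is complete, delete $P$ and $Q$ and append $Y$ to the cells of $U$. We have used at most $2+K+Km$ moves.

Under either rule, the new end is below the current $y_Q$, hence below $z$. ∎

**Proposition 4.8.** *For each $k$ and $r$ there is $N$ such that, for all $m$, the word $W_k$ has a realization with a counter of value at least $m$ and with end at most $F(2^{N(m+1)})$.*

*Proof.* We first lay out the required points in the rationals. Place the counter and its $m$ intervals, and then the cells of $W_k$ in order. In each interval $[y,z]$, place $r+1$ nested intervals to witness that it is a room. Between $G^+$ and $y$ in the last cell, place in succession the cell $B_k$ for the request, a tuple for $hB_k$, and a tuple for $fE_0$. Between the cell $P$ of each level and the next cell, place a tuple for $fP$.

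Every remaining requirement asks for an embedding with finitely many prescribed values, or with values in prescribed intervals. Choose the latter values as new interior points of those intervals, in increasing order. For (4.1), first choose $uD$ and $u(G^-)$ between $G^+$ and $y$, and then treat $G\to uD$.

We obtain at most $N(m+1)$ points, with $N$ depending only on $k$ and $r$, and a list of increasing partial maps on them. Each map moves all its arguments upward. Whenever a critical point is prescribed, it is the least argument. Send the $i$th point to $\kappa_{2^i}$ and apply Lemma 2.3. ∎

## 5. The theory of a word

This section does not use embeddings. We work in the language $\{\in,=\}$. The classes $\Sigma_n$ and $\Pi_n$ are the cumulative prenex classes over the bounded ($\Delta_0$) formulas, and formulas are put in prenex form when necessary. The relativization of $\varphi$ to $c$ is $\varphi^c$. Foundation is not assumed.

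Fix a $\Pi_1$ sentence $\pi$. Also fix a $\Pi_2$ sentence $\mathsf B$ asserting extensionality and closure under a finite list of operations. The list consists of $x\cup\{y\}$ and some operations $\{y\in x:\varphi(y,\bar p)\}$ with $\varphi\in\Delta_0$, including those for $y\ne y$ and $y\notin y$. A model of $\mathsf B$ thus has an empty set and no universal set.

For a string $U$, let $U^\flat$ be obtained by emptying all slots before its last level.

**Definition 5.5** below will use the formulas $T_s(W)$ and $R_s(W)$, which we define together by recursion on the size of $W$.

**Definition 5.1.** Let $c$ be the last level of $W$, let $\bar d$ list its other levels, and let $W^-$ be the part of $W$ before $\langle c\rangle$.

The formula $T_s(W)$ has free variables $\bar d$, and treats $c$ as the universe. It is the conjunction of $\mathsf B$, of $R_s(W^-)$ (or of $\pi$, if $c=o$), and of the *reflection axioms* for the requests in the slots of $c$.

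The $\Delta_0$ formula $R_s(W)$ says that $c$ is transitive, $\bar d\in c$, and $T_s(W)^c$.

To define the reflection axioms, let $(a,C)$ be in a slot of $c$ of index $n$, preceded by $U$. Put $V=U^\flat C$, a word of smaller size, and let $b$ be its last level. For each level $v$ of $V$ from $a$ onward, take new variables $v',v''$. Primes on a formula or tuple denote the corresponding substitutions; levels before $a$ are unchanged. For every $\Sigma_n$ formula $\psi(\bar x,\bar d)$ of length at most $s$, there is an axiom
$$\forall\bar x\in a\,\bigl(\psi(\bar x,\bar d)\rightarrow\chi(\bar x)\bigr),\tag{5.1}$$
where $\chi(\bar x)$ is
$$\exists\bar v',\bar v''\in a\,\bigl(\bar x\in a'\wedge a''=b'\wedge R_s(V)'\wedge R_s(V)''\wedge\psi^{c'}(\bar x,\bar d')\wedge\psi^{c''}(\bar x,\bar d'')\bigr).$$
If $a=c$, the bounds "$\in a$" are omitted.

So $\psi$ is reflected to two copies of $V$, and the last level of the first copy is the origin of the second. The formula $\chi$ is $\Sigma_1$, and is $\Delta_0$ if $a\ne c$.

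Unwinding the definition, $R_s(W)$ says that the levels are transitive models of $\mathsf B$, each belonging to all later ones, that $o$ satisfies $\pi$, and that each level satisfies the reflection axioms of its slots.

**Lemma 5.2.** *If $V\sqsubseteq W$ and $s\le s'$, then $R_{s'}(W)$ implies $R_s(V)$. For each request in a slot of $V$, its reflection axioms in $W$ with parameter $s'$ imply those in $V$ with parameter $s$.*

*Proof.* Induct on the size of $V$. It suffices to prove the second assertion. Let the slot containing $(a,C)$ be preceded by $V_0$ in $V$ and by $W_0$ in $W$. Its level and index are the same in both words, so the axioms in $W$ cover all the required formulas $\psi$. Moreover $V_0^\flat C\sqsubseteq W_0^\flat C$, and these words have the same last level. Apply the induction hypothesis to both copies in $\chi$. ∎

We use cut elimination in the following standard form. Suppose that finitely many axioms $\forall\bar u\,\eta(\bar u)$, with $\eta\in\Sigma_n$ and $n\ge1$, are inconsistent; include the equality axioms among them. Then the empty sequent has a cut-free derivation in the one-sided sequent calculus, with the additional rule
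$$\text{from }\ \Gamma,\neg\eta(\bar u)\ \text{ infer }\ \Gamma.\tag{5.2}$$
All its sequents consist of $\Pi_n$ formulas, and the parameters of the axioms are not used as eigenvariables. The derivation is obtained primitive recursively from any refutation.

The next lemma is a version of Parikh's bounding argument [10].

**Lemma 5.3.** *From a refutation of finitely many formulas $\forall\bar x\,\exists\bar y\,\delta(\bar x,\bar y,\bar d)$, with $\delta\in\Delta_0$, one can primitive recursively find $l$ with the following property. No structure has nonempty transitive classes $M_0\subseteq\dots\subseteq M_l$ such that $\bar d\in M_0$ and*
$$\forall\bar x\in M_i\ \exists\bar y\in M_{i+1}\ \delta$$
*for all these $\delta$ and all $i<l$.*

*Proof.* Eliminate cuts and invert the unbounded universal quantifiers. All sequents are then $\Delta_0$, and (5.2) infers $\Gamma$ from $\Gamma,\neg\delta(\bar x,\bar y,\bar d)$ with $\bar y$ new. Let $l$ be the height of the derivation. Given such classes, induction shows that a sequent of height at most $i$ is true under every assignment in $M_{l-i}$. Transitivity handles the bounded quantifiers, and the witnesses in the next class handle (5.2). This is impossible for the empty sequent. ∎

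**Proposition 5.4.** *If $W$ is nonterminal and $T_s(W)$ is inconsistent, then $T_{s'}(W\{K\})$ is inconsistent for some $K$ and $s'$. These numbers and the new refutation are obtained primitive recursively from $W$, $s$, and the given refutation.*

*Proof.* There are three cases.

*Case 1: rule* (S) *applies.* This case follows the proof of Beklemishev's reduction property [3]. Let $W=U[\Sigma_0][\Sigma]$, where the last slot has index $n+1\ge2$. All conjuncts of $T_s(W)$ are $\Pi_{n+1}$. So there is a derivation of the empty sequent as above, consisting of $\Pi_n$ formulas. Let $K\ge1$ bound its height.

The number $s'\ge s$ will be specified below. Let $\Phi_i$ be the conjunction of $\mathsf B$, of $R_s(W^-)$, and of the reflection axioms with parameter $s'$ for the slots of $c$ in $U[\Sigma_i]$. Then $\Phi_{i+1}$ implies $\Phi_i$. By Lemma 5.2, $T_{s'}(W\{K\})$ implies $\Phi_K$. It is therefore enough to show that $\Phi_i$ implies $\bigvee\Gamma$ for each sequent $\Gamma$ of height at most $i$ in the derivation.

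We induct on $i$. Logical inferences are immediate, and $\Phi_0$ implies all the axioms except those for $\Sigma$. So consider an inference (5.2) for an axiom (5.1) of $(a,C)\in\Sigma$. Write $\psi=\exists\bar y\,\psi_0$ with $\psi_0\in\Pi_n$. The induction hypothesis gives the logical implication
$$\Phi_i\wedge\neg\bigvee\Gamma\ \longrightarrow\ \bar x\in a\wedge\psi_0(\bar x,\bar y,\bar d)\wedge\neg\chi(\bar x).\tag{5.3}$$
Take new variables $\bar z$, and let $\psi_1(\bar z,\bar d)$ be the existential closure, over all other variables, of
$$\neg\bigvee\Gamma\ \wedge\ R_s(W^-)\ \wedge\ \bar x=\bar z.$$
This is a $\Sigma_n$ formula, and it does not depend on $s'$. Choose $s'$ to bound the lengths of all such formulas arising from the derivation.

Now assume $\Phi_{i+1}\wedge\neg\bigvee\Gamma$. Then $\psi_1(\bar x,\bar d)$ holds, and (5.3) gives $\bar x\in a$ and $\neg\chi(\bar x)$. Apply to $\psi_1$ the reflection axiom of $(a,[\Sigma_i]C)\in\Sigma_{i+1}$. We get two copies satisfying $R_{s'}(U^\flat[\Sigma_i]C)$, with $\bar x\in a'$ and $a''=b'$, such that $\psi_1$ holds in both $c'$ and $c''$.

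With $\bar d$ read as $\bar d'$, the set $c'$ satisfies $\Phi_i$. The conjunct $R_s(W^-)$ comes from $\psi_1$, and the other conjuncts come from $R_{s'}(U^\flat[\Sigma_i]C)'$. The set $c'$ also satisfies $\neg\bigvee\Gamma$ under an assignment giving $\bar x$ its original values. Applying (5.3) inside $c'$, we get $\psi^{c'}(\bar x,\bar d')$. The same argument applies to $c''$.

By Lemma 5.2, both copies satisfy $R_s(U^\flat[\Sigma_0]C)$. They therefore witness $\chi(\bar x)$, a contradiction.

In the other two cases $W=U\langle c\rangle[\Sigma]$, and only $\Sigma_1$ formulas are reflected at $c$. All conjuncts of $T_s(W)$ are $\Pi_2$, and the reflection axioms with origin other than $c$ are $\Pi_1$. Take $l$ from Lemma 5.3. Starting from a model of $T_{s'}(W\{K\})$, we will produce classes which that lemma forbids. Let $e$ be the last level of $W\{K\}$.

*Case 2: rule* (L) *applies, and some request in $\Sigma$ has origin $c$.* Put $K=l+1$ and $s'=s$. For $i\le l$, let $M_i$ be the first level of $Z_{i+1}$. These are increasing transitive models of $\mathsf B$ containing the levels of $U$. Also $R_s(U)$ holds, by Lemma 5.2.

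Suppose $(c,C)\in\Sigma$, and $\psi(\bar x,\bar d)$ holds with $\bar x$ and its existential witnesses in $M_i$. Consider the two overlapping copies in the occurrence of $\operatorname{gl}(c,C)$ in $Z_{i+1}$. Their first levels include $M_i$, so both satisfy $\psi$. By Lemma 5.2 these copies witness $\chi(\bar x)$, and all their levels belong to $M_{i+1}$.

Suppose $(a,C)\in\Sigma$ with $a\ne c$, and $\psi(\bar x,\bar d)$ holds with $\bar x\in a$. The axiom of $(a,\langle c\rangle C)\in\Sigma'$ gives two copies in which $\psi$ holds at $e'$ and at $e''$. Since $e'\in c'$, $e''\in c''$, and $\psi$ is $\Sigma_1$, it also holds at $c'$ and at $c''$. Lemma 5.2 now gives $\chi(\bar x)$. Thus the classes $M_i$ contradict Lemma 5.3.

*Case 3: rule* (L) *applies, and no request in $\Sigma$ has origin $c$.* Now $W\{K\}=U[\emptyset]^K[\Sigma']$, and $e$ is the last level of $U$. Let $M$ be a model of $T_{s'}(W\{K\})$, where $K$ and $s'\ge s$ are still to be chosen. We build a finite part of a closure of $M$, in the manner of Jensen's rudimentary closure [7].

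Form $M_0$ by adding an element, denoted $e$, whose members are all the elements of $M$. Since $M$ has no universal set, $M_0$ is extensional. By Lemma 5.2, it satisfies $R_s(U)$.

Given $M_i$, each operation of $\mathsf B$ with arguments in $M_i$ defines a subclass of $M_i$. Form $M_{i+1}$ by adding one element for each such subclass which is not already the extension of an element. This is an extensional end extension of $M_i$. It contains the witnesses required by $\mathsf B$ for arguments in $M_i$.

The structure $M_{i+1}$ is uniformly interpretable in $M_i$: name an element by an operation and its arguments, and identify coextensive names. Hence, for each $\Sigma_1$ formula $\psi$, there is a formula $\psi^*$, depending only on $\psi$ and $l$, such that
$$M\models\psi^*(\bar x,\bar d_0)\iff M_l\models\psi(\bar x,\bar d_0,e).$$
Here $\bar d_0$ lists the levels of $U$ before $e$. Choose $K$ and $s'$ so that, for all $\psi$ of length at most $s$, the formula $\psi^*$ is $\Sigma_K$ and has length at most $s'$.

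Suppose the same construction is applied to a transitive model $e'$ of $\mathsf B$ which belongs to a model $c'$ of $\mathsf B$. By induction on $i$, evaluating the operations in $c'$ identifies the $i$th stage with a transitive subclass of $c'$. Since $\psi$ is $\Sigma_1$, it follows that
$$e'\models\psi^*(\bar x,\bar d_0')\quad\text{implies}\quad c'\models\psi(\bar x,\bar d_0',e').\tag{5.4}$$

Now let $(a,C)\in\Sigma$, $\bar x\in a$, and $M_l\models\psi(\bar x,\bar d_0,e)$. In $M$, apply to $\psi^*$ the axiom of $(a,\langle c\rangle C)$, whose slot has index greater than $K$. By (5.4) and Lemma 5.2, the resulting copies witness $\chi(\bar x)$ in $M_l$. This includes the case $a=e$. So $M_l$ satisfies all the reflection axioms for $\Sigma$, and again the classes $M_i$ contradict Lemma 5.3.

It remains to check effectiveness. The structures in Cases 2 and 3 are defined by explicit formulas. The inductions in Lemmas 5.2 and 5.3 and in the three cases run over given finite words, formulas, derivations, and stages $i\le l$. Each step substitutes into, relativizes, or combines first-order proofs already constructed. Together with cut elimination, this makes the whole transformation primitive recursive. ∎

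**Definition 5.5.** A word $W$ is *$m$-refutable* if, for some $s\le m$, there is a refutation of $T_s(W)$ such that $W$, $T_s(W)$, and the refutation all have size at most $m$.

By Proposition 5.4, there is a primitive recursive function $q$, independent of $\pi$, with the following property. If $W$ is nonterminal and $m$-refutable, then $W\{K\}$ is $q(m)$-refutable for some $K\le q(m)$. We may assume that $q(m)$ also bounds the number $l$ of Lemma 5.3 for refutations of size at most $m$.

## 6. The strength of the freeness of $A_\infty$

**Theorem 6.1.** *Suppose $A_\infty$ is free. If $g$ is a provably total recursive function of $Z_2$, then $g(n)<F(n)$ for all sufficiently large $n$.*

*Proof.* We first show that
$$g(n)\le F(p(n))\quad\text{for some primitive recursive }p\text{ and all }n.\tag{6.1}$$

Let $\mathsf S$ be the following set theory. Its axioms are extensionality, closure under $x\cup\{y\}$, full separation, and the existence of a set which contains $\emptyset$ and is closed under $x\cup\{y\}$. In $\mathsf S$ there is a least such set, $\mathit{HF}$. Separation gives induction over $\mathit{HF}$ for all formulas, and the finite ordinals, with the sets of finite ordinals, interpret $Z_2$ in the usual way.

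Choose a $\Delta_0$ formula $\delta(x,w)$ saying that $w$ contains a halting computation of $g$ on input $x$, its output, and the auxiliary sets needed to bound the quantifiers. Some finite fragment $\mathsf S_0$ proves that $\mathit{HF}$ exists and that every finite ordinal $x$ has a witness $w\in\mathit{HF}$.

For each separation formula $\varphi(y,\bar p)$ of $\mathsf S_0$, include the operation $\{y\in x:\varphi^u(y,\bar p)\}$ in $\mathsf B$. Given $n$, take for $\pi$ the sentence
$$\forall x,w\ \neg\bigl(x=n\wedge\delta(x,w)\bigr),$$
where $x=n$ is written as a $\Delta_0$ formula.

We claim that $T_s(W_k)$ is inconsistent for suitable $k$ and $s$ not depending on $n$. Let $\varphi(\bar x)$ be any fixed formula. If $k$ and $s$ are large enough, then $T_s(W_k)$ implies
$$\forall\bar x\in a\,\bigl(\varphi^a(\bar x)\leftrightarrow\varphi(\bar x)\bigr).\tag{6.2}$$
Indeed, reflecting $\varphi^a\wedge\neg\varphi$ would give $\neg\varphi^{b'}$ from the first copy and $\varphi^{a''}$ from the second, although $a''=b'$. The other direction is symmetric.

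Now let $\varphi$ be a separation formula of $\mathsf S_0$, and let $x,\bar p\in a$. By $\mathsf B$ and (6.2), the set $\{y\in x:\varphi(y,\bar p)\}$ exists. By (6.2) for the formula asserting its existence, this instance of separation holds in $a$. The set $o\in a$ witnesses the infinity axiom. Hence $a\models\mathsf S_0$, and $\mathit{HF}^a\subseteq o$. So $o$ contains $n$ and some $w$ with $\delta(n,w)$, contrary to $\pi^o$. This proves the claim.

The argument shows that $W_k$ is $m_0(n)$-refutable for a primitive recursive function $m_0\ge2$. Choose $r\ge1$ such that $(q(m)+1)(m+2)\le H_r(m)$ for all $m\ge2$. By Proposition 4.8, $W_k$ has a realization with a counter of value at least $m_0(n)$ and with end at most
$$F(p(n)),\qquad\text{where }p(n)=2^{N(m_0(n)+1)}.$$

Suppose a nonterminal word is $m$-refutable and is realized with a counter of value at least $m$. Propositions 5.4 and 4.7 give a word with the same two properties for $H_r(m)$, whose realization has a smaller end. Ends are natural numbers, so this process reaches a terminal word. That word is $m$-refutable for some $m$, and it is realized with a counter of value at least $m$ and with end at most $F(p(n))$.

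The theory of a terminal word is $\mathsf B\wedge\pi$. Apply Lemma 5.3 to the actual finite ranks $M_i=V_{i+1}$. They supply the witnesses for $\mathsf B$, so $\pi$ has a counterexample in $V_{q(m)}$. Hence $g(n)\le q(m)\le H_r(m)$.

Finally, apply Lemma 4.3(ii) to an $r$-room in the last cell. It gives a counter of value at least $H_r(m)$ lying below the end of the realization. Therefore $H_r(m)\le F(p(n))$, and (6.1) follows.

To remove $p$, let $\alpha$ be an increasing version of the Ackermann function. Apply (6.1) to the provably total function
$$g^*(n)=1+\max\{g(i):i\le\alpha(n+1)\}.$$
Since $\alpha$ eventually dominates every primitive recursive function, $g^*(n)\le F(\alpha(n))$ for large $n$. For such $n$ and $\alpha(n)\le i\le\alpha(n+1)$, we have $g(i)<F(\alpha(n))\le F(i)$. ∎

**Corollary 6.2.** *None of the equivalent statements in Theorem 2.1 is provable in $Z_2$, even with all true $\Pi^0_1$ sentences added. The freeness of $A_\infty$ is not provable in ZFC without the power set axiom.*

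*Proof.* Suppose that $Z_2$ together with a true sentence $\forall y\,\rho(y)$, where $\rho$ is bounded, proves that $F$ is total. Then $F$ is total, so $A_\infty$ is free. Let $g(n)$ be the least $y$ such that either $\neg\rho(y)$ or $u_n\ne0$ in $A_y$. This function is provably total in $Z_2$ and equals $F+1$, contradicting Theorem 6.1.

The last assertion follows because ZFC without power set is conservative over $Z_2$ for arithmetical sentences (see [12, Chapter VII]). ∎

Dougherty and Jech [6, §10] asked whether the existence of a nontrivial *two-sorted* embedding algebra is as strong as that of a nontrivial embedding algebra. The two-sorted algebras form a finitely axiomatized first-order class. So, in $Z_2$, the existence of one is equivalent to a $\Pi^0_1$ consistency statement, which is true if $A_\infty$ is free. In that case, Corollary 6.2 shows that $Z_2$ does not prove the implication from the first existence statement to the second.

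## 7. Open problems and acknowledgments

We have not decided whether ZFC proves that $A_\infty$ is free. The upper bound recorded in [6] is the existence of an $n$-huge cardinal for each $n$, so a large gap remains. One could try to reach the power set axiom by letting the two copies in (5.1) share several levels. Rewriting then inserts letters between the shared levels, and we do not know how to preserve the exact overlap required in (R2).

The technique of applying embeddings to finite diagrams of critical points is due to Dougherty [5]. Qi [11] developed it into a system of patterns with a growing counter, and that system is the closest predecessor of section 4. Copying finite patterns is also central to Carlson's patterns of resemblance [4] and to the Bashicu matrix system. Replacing reflection by iterated weaker reflection is a standard idea in proof theory. Section 5 takes its form from Beklemishev [3]; related ideas occur in the analyses of reflection and stability by Rathjen and Arai (see [2]), and in the reflection calculus of Pakhomov and Lazar [9].
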